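\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]

\newcommand{\bu}{\mathbf{u}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\Rey}{\mathrm{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\wall}{\mathrm{wall}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}

\begin{document}

\title[Channel flows with large drag]{Channel flows driven by a pressure gradient with arbitrarily large drag relative to the laminar flow}
\author{Claude}
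\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Navier-Stokes equations in a periodic channel with no-slip walls, driven by a uniform pressure gradient. The known estimates for stationary statistical solutions place the skin friction coefficient $C_f$ between a multiple of $1/\Rey$ and a constant, and the laminar flow has $C_f=12/\Rey$. We prove that exact solutions exceed the laminar friction by an arbitrarily large factor. For every $N>1$ and every sufficiently large Reynolds number there is a smooth travelling wave, with period comparable to the height of the channel, for which $C_f=12N/\Rey$. We also show that every channel of fixed dimensions carries waves whose friction exceeds the laminar one by a factor independent of $\Rey$. Finally, we determine the limiting velocity profile, which is flat in the core of the channel and parabolic near the walls.
\end{abstract}

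\maketitle

\section{Introduction}

One of the oldest observations on turbulence is that a fast flow through a channel meets far more resistance than the laminar solution predicts. The plane Poiseuille flow has skin friction coefficient $C_f=12/\Rey$, while experiments and closure arguments suggest $C_f\sim(\ln\Rey)^{-2}$. The ratio of the observed friction to the laminar friction thus grows without bound with the Reynolds number.

Rigorous work on this question has concentrated on estimates valid for all solutions. Constantin and Doering \cite{CD} bounded $C_f$ by a constant using background flows. Ramos, Rosa and Temam \cite{RRT} showed that every stationary statistical solution satisfies
\[
 \frac{10.88}{\Rey}\le C_f\le 0.484+O\Bigl(\frac1{\Rey}\Bigr),
\]
whatever the periods of the channel. The Poiseuille flow attains the order of the lower bound. To our knowledge, no family of solutions with $C_f\,\Rey$ unbounded was known. It had therefore not been excluded that all statistical solutions obey the laminar scaling $C_f\le C/\Rey$.

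Non-laminar solutions have been approached in several ways. Grenier, Guo and Nguyen \cite{GGN} proved the instability of the Poiseuille flow to long waves. Li, Wang and Zhang \cite{LWZ} recently constructed the travelling waves that bifurcate from its neutral curve, which are small perturbations of the laminar flow. Waves of larger amplitude have been studied by formal asymptotics \cite{BB,DW} and by computation \cite{DW,J,W}. In particular, the two-dimensional simulations of Falkovich and Vladimirova \cite{FV} show a jet that meanders between two rows of eddies.

This paper shows that the laminar scaling fails. More precisely, for every $N>1$ and every sufficiently large Reynolds number we construct a smooth travelling wave with
\[
 C_f=\frac{12N}{\Rey}.
\]
Each wave carries a stationary statistical solution. Hence the supremum of $C_f\,\Rey$, over all periods and all statistical solutions with Reynolds number $\Rey$, tends to infinity. We also obtain waves with $C_f\ge 12N_0/\Rey$, for some $N_0>1$, in every channel of fixed dimensions. We do not obtain a rate of growth for $C_f\,\Rey$, and the logarithmic law remains open.

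The mechanism is as follows. In the frame of the wave, the core of the channel contains two rows of weak eddies separated by a thin jet. If the eddies have velocity $\eps$, they create a pressure of order $\eps^2$. This pressure reaches the walls, where it drives a Stokes layer of thickness $\nu^{1/2}$ and produces an additional stress of order $\nu^{1/2}\eps^4$. The stress must balance the driving force on the core, which is of order $\nu$, and this suggests $\eps\sim\nu^{1/8}$. The core then moves almost as a rigid body.

The limiting eddies have corners, and we do not attempt an asymptotic expansion. We use instead the Leray-Schauder degree \cite{LS}, with a priori estimates along a deformation to an explicit problem. Several ingredients are classical. The homogenization of vorticity in eddies goes back to Prandtl and Batchelor \cite{B}; see \cite{RY} for the scalar analogue and \cite{FGLT} for a rigorous construction with one eddy. Our estimate of oscillations along streamlines is of the kind used in \cite{NPR}. We also use moving planes \cite{BN}, a quotient estimate similar to that of \cite{GN}, and an extension of boundary data in the manner of Hopf \cite{H}.

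The paper is organized as follows. Section 2 fixes the setting, states the results and reduces them to one proposition. Section 3 studies the limiting flow in the core, and Section 4 introduces the deformation. The a priori estimates are derived in Sections 5 and 6, away from the walls and near the walls respectively. Section 7 computes the degree. Section 8 compares the waves with the plane Poiseuille flow.

\section{Mathematical framework and main results}

We consider the equations
\begin{equation}\label{NS}
 \partial_t\bu-\nu\Delta\bu+(\bu\cdot\nabla)\bu+\nabla p=\frac P{L_x}\be_1,\qquad \nabla\cdot\bu=0,
\end{equation}
for $0<z<h$. The velocity vanishes at $z=0,h$, and $\bu,p$ have periods $L_x,L_y$ in $x,y$. As in \cite{RRT}, $U$ is the mean longitudinal velocity, and we set
\[
 \Rey=\frac{Uh}\nu,\qquad C_f=\frac{Ph}{L_xU^2},\qquad G=\frac{Ph^3}{\nu^2L_x}=C_f\,\Rey^2 .
\]

A \emph{travelling wave} will be a smooth solution that depends only on $x-U_ct$ and $z$, for some speed $U_c$, and has no spanwise component. The period $L_y$ is then arbitrary. The uniform probability measure on the translates of a wave is invariant, and the energy equation holds on its support. It is therefore a stationary statistical solution in the sense of \cite{FMRT,RRT}, with the same $U$, $\Rey$ and $C_f$ as the wave.

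\begin{thm}\label{main}
Let $N>1$, and define $\delta\in(0,1)$ by $\delta^2(3-\delta)=2/N$. For every sufficiently large $\Rey$ there are $L_x$, $P$ and a travelling wave with Reynolds number $\Rey$ such that
\[
 C_f=\frac{12N}{\Rey}.
\]
The ratio $L_x/((1-\delta)h)$ lies between two absolute positive constants. As $\Rey\to\infty$, the velocity divided by $Ph^2/(\nu L_x)$ converges uniformly to
\[
 \tfrac12\zeta(\delta-\zeta)\,\be_1,\qquad \zeta=\min\Bigl\{\frac zh,\ 1-\frac zh,\ \frac\delta2\Bigr\}.
\]
\end{thm}

Since $N$ is arbitrary, we have the following consequence.

\begin{cor}
The supremum of $C_f\,\Rey$, over all periods and all stationary statistical solutions with Reynolds number $\Rey$, tends to infinity with $\Rey$.
\end{cor}

\begin{thm}\label{fixed}
Let $L_x,L_y,h,\nu$ be given. There is $N_0>1$, depending only on $L_x/h$, such that for every sufficiently large $P$ there is a travelling wave with $C_f\ge12N_0/\Rey$. The Reynolds numbers of these waves tend to infinity with $P$.
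\end{thm}

We now choose units adapted to the core. For $d\ge0$ let
\[
 H=1+d,\qquad Q=\frac{d^3}6,\qquad \psi_0(z)=-\frac{\sgn z}6(|z|-1)_+^3 .
\]
The channel becomes $\Omega=\TT_L\times(-H,H)$, where $\TT_L$ is the circle of length $L$, and we write $\alpha=2\pi/L$. In the frame of the wave let $\bu=(u,w)=(\psi_z,-\psi_x)$. We seek solutions of
\begin{equation}\label{steady}
\begin{gathered}
 (\bu\cdot\nabla)\bu+\nabla p=\nu\Delta\bu+\nu\be_1,\\
 \psi=\pm Q,\quad u=-U_c\quad\text{at }z=\mp H .
\end{gathered}
\end{equation}
In these units
\begin{equation}\label{units}
 G=\frac{8H^3}\nu,\qquad U=U_c-\frac QH,\qquad C_f\,\Rey=\frac{4H^2}U .
\end{equation}
Solutions of \eqref{steady} rescale to travelling waves of \eqref{NS} with the same $G$ and with $L_x/h=L/2H$. Functions with different $L$ or $H$ will be compared after a linear change of variables.

\begin{prop}\label{cont}
There are absolute constants $0<L_1<L_2$ with the following property. Let $0<d_1<d_2$. For every sufficiently large $G$ there is a set of smooth solutions $(d,L,\psi)$ of \eqref{steady}, with $\nu=8H^3/G$, $d\in[d_1,d_2]$ and $L\in(L_1,L_2)$, which is connected in $\mathbb R^2\times C^1$ and meets both $d=d_1$ and $d=d_2$. Uniformly on this set, $\|\psi-\psi_0\|_{C^1}\to0$ as $G\to\infty$.
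\end{prop}

\begin{proof}[Proof of Theorems \ref{main} and \ref{fixed}]
On these sets $U_c=d^2/2+o(1)$. By \eqref{units},
\[
 \frac{C_f\,\Rey}{12}=n(d)+o(1),\qquad n(d)=\frac2{(d/H)^2(3-d/H)} .
\]
The function $n$ decreases from $\infty$ to $1$. For Theorem \ref{main}, choose $n(d_2)<N<n(d_1)$ and $G=12N\Rey$. By connectedness, some solution has friction factor exactly $N$ times the laminar one. The identity $G=C_f\Rey^2$ shows that its Reynolds number is the prescribed one. Moreover $d/H\to\delta$, which gives the period and the profile.

For Theorem \ref{fixed}, take $d_1=1$. Choose an integer $j$, and then $d_2$, such that
\[
 \frac{L_2}{2(1+d_2)}<\frac{L_x}{jh}<\frac{L_1}4 .
\]
By connectedness, some solution has period $L_x/j$. Any $N_0\in(1,n(d_2))$ will do.
\end{proof}

The rest of the paper proves Proposition \ref{cont}. We use the following conventions. The mean of $f$ in $x$ is $\bar f$, and $\tilde f=f-\bar f$. Its Fourier coefficient at $k\in\alpha\mathbb Z$ is $\hat f$, and $\|f\|$ is its $L^2$ norm. The \emph{mirror image} of $(x,z)$ is $(x+L/2,-z)$, and a function is \emph{symmetric} if it is odd under this map. A \emph{loop} is a non-contractible simple closed curve. A \emph{streamline} is a component of a regular level set of $\psi$. We set $p_0=(L/2,-1/2)$ and denote its mirror image by $p_1$.

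\section{The flow in the core}

Fix an even function $b\in C_c^\infty(-\frac14,\frac14)$ with $0\le b\le1$ and $b\not\equiv0$, and fix $A_0$ with $A_0\int b>4$. Let $\Pi$ be the path that joins $(1,0)$ to $(1,A_0)$ and then to $(0,A_0)$ by straight segments. Put $S=\TT_L\times(-1,1)$ and
\[
 m(\Psi)=\max_x\Psi_z(x,-1).
\]

\begin{defn}\label{core}
A \emph{core solution} with parameters $(t,A)\in\Pi$ consists of $L>0$ and symmetric functions $\Psi\in C^1(\bar S)$ and $\sigma$, with $|\sigma|\le1$, such that
\begin{equation}\label{LP}
\begin{gathered}
 -\Delta\Psi=t\sigma+(1-t)zb+Ab\cos\alpha x,\qquad \Psi|_{\partial S}=0,\\
 m(\Psi)=0,\qquad \int_Sb\,\Psi\sin\alpha x=0,
\end{gathered}
\end{equation}
and the following conditions hold:
\begin{enumerate}
\item[(S1)] $\sigma$ is constant on each component of $\{\Psi\ne0\}$, and $\sigma\Psi\ge0$;
\item[(S2)] $\Psi(p_0)<0$, and $\sigma=-1$ on the component containing $p_0$;
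\item[(S3)] if $\Psi<0$ on a line $z=\mathrm{const}<0$, then $\sigma\le0$ below that line.
\end{enumerate}
The solution is \emph{nodal} if $\Psi$ is even in $x$, $\Psi_x<0$ in $(0,L/2)\times(-1,1)$, and $\Psi(L/4,z)<0$ for $-1<z<0$.
\end{defn}

Let $\Kc$ be the set of all nodal $(t,A,L,\Psi)$, and let $\Kc_0$ be its section at $(t,A)=(1,0)$. The section $\Kc_0$ describes the waves. The other parameter values serve to compute the degree.

\begin{rmk}\label{triangle}
The set $\Kc_0$ contains an explicit element with $L=4/\sqrt3$. In the equilateral triangle with vertices $(0,-1)$, $(L,-1)$ and $(L/2,1)$, let $\Psi$ be $-\frac12$ times the product of the distances to the sides. Extend it by odd reflection across the slanted sides. Then $-\Delta\Psi=\sgn\Psi$.
\end{rmk}

At the other end of $\Pi$ the problem is linear. Define $\Psi_*$ and $g_L$, both vanishing at $z=\pm1$, by $-\Psi_*''=zb$ and $-g_L''+\alpha^2g_L=b$. Then
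\begin{equation}\label{gL}
 -1<\Psi_*'(-1)<0,\qquad g_L'(-1)=\int\frac{b(z)\cosh\alpha z}{2\cosh\alpha}\,dz .
\end{equation}
The last expression increases strictly with $L$, from $0$ to $\frac12\int b$. Hence for $t=0$ exactly one $L$ and one $\Psi$ satisfy \eqref{LP}. This function, $\Psi=\Psi_*+A_0g_L\cos\alpha x$, is nodal.

For a core solution we introduce
\begin{align*}
 v_\lambda(x,z)&=\Psi(x,z)-\Psi(2\lambda-x,z)&&\text{on }\Sigma_\lambda=(\lambda-L/2,\lambda)\times(-1,1),\\
 Y(x,z)&=\Psi(x,z)+\Psi(x+L/2,z)&&\text{on }\TT_L\times(0,1).
\end{align*}
Both functions vanish on the boundaries of their domains.

\begin{lem}\label{nodal}
A nodal solution has the following properties.
\begin{enumerate}
\item[(i)] In the lower half, $\sigma=-1$ wherever $\Psi<0$. The function $\sigma$ is even in $x$ and nonincreasing on $(0,L/2)$.
\item[(ii)] For $0<\lambda<L/2$, the function $v_\lambda$ is positive and superharmonic. The function $\Psi_z(\cdot,-1)$ vanishes at $0$ and decreases strictly on $[0,L/2]$.
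\item[(iii)] $Y$ is positive and superharmonic, and $\Psi_z(L/4,0)>0$.
\item[(iv)] If $(t,A)=(1,0)$, then $\Psi\ge0$ on $x=0$.
\end{enumerate}
\end{lem}

\begin{proof}
A point of the lower half at which $\Psi<0$ is joined to $p_0$ within $\{\Psi<0\}$ by a horizontal and a vertical segment. The zero set of $\Psi$ has measure zero. Thus (i) follows from (S1), (S2) and the symmetry, and (ii) follows from (i) and Hopf's lemma.

In the upper half, $\sigma=1$ for $|x|<L/4$. Hence $\sigma(x,z)+\sigma(x+L/2,z)\ge0$ there, and $Y$ is superharmonic. Since $Y=2\Psi$ on $x=L/4$, we obtain (iii).

If $\Psi(0,z)<0$ for some $z$, then $z<0$ and $\Psi<0$ on the whole horizontal line. When $(t,A)=(1,0)$, condition (S3) makes $\Psi$ subharmonic below that line. Hopf's lemma then gives $m(\Psi)<0$, a contradiction.
\end{proof}

\begin{prop}\label{compact}
The set $\Kc$ is compact in $\Pi\times(0,\infty)\times C^1$.
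\end{prop}

\begin{proof}
\emph{Lower bound for $L$.} For small $L$, the bound on $\Delta\Psi$ gives $|\nabla\tilde\Psi|\le CL$. As $m(\Psi)=0$, it follows that $|\bar\Psi_z(\pm1)|\le CL$. On the other hand, $z\bar\sigma\ge0$ and
\[
 \bar\Psi_z(-1)=-\frac12\int_{-1}^1 z\bigl(t\bar\sigma+(1-t)zb\bigr)\,dz\le-c(1-t).
\]
Hence $t\ge1/2$. The function $\bar Y=2\bar\Psi$ is concave on $(0,1)$, so $a=\bar Y(1/2)$ satisfies $0<a\le CL$.

Let $1/4\le z\le3/4$. The mean value inequality on discs of radius $1/4$ gives $Y\ge ca$. Therefore both $\Psi(x,z)$ and $\Psi(x+L/2,z)$ are positive for $|x-L/4|\le c\min(a/L,L)$, and $\sigma=1$ at both points. This yields $-\bar Y''\ge c\min(a/L^2,1)$, and so $a\ge c\min(a/L^2,1)$. This is impossible for small $L$.

\emph{Upper bound for $L$.} If $A=A_0$, then $0\ge\Psi_z(0,-1)\ge A_0g_L'(-1)-1$, and \eqref{gL} bounds $L$.

Suppose now that $t=1$ and $L\to\infty$. By monotonicity in $x$, suitable translates centred in $(L/4-\sqrt L,L/4)$ converge locally in $C^1$ to a function $\Psi_\infty(z)$. The term $Ab\cos\alpha x$ disappears in the limit, so $|\Psi_\infty''|\le1$. On $(0,1)$ we have $\Psi_\infty\ge0$ and $\Psi_\infty''=-1$. Thus $\Psi_\infty=(1-z)(z+a)/2$ there, for some $a\ge0$. By (S1), the formula persists down to $z=-a$, and $a<1$ because $\Psi_\infty'(-1)\le0$. The slope at $-a$ is $(1+a)/2$. It is also at most $(1-a)/2$, since $\Psi_\infty$ vanishes at $-1$ and at $-a$. Hence $a=0$.

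It follows that $\Psi$ vanishes on a curve $\Gamma$ converging to $z=0$, on which $|\nabla\Psi|\to1/2$ and across which $\sigma$ jumps by $2$. The positive function $v=-\Psi_x$ satisfies $-\Delta v\ge2v|\nabla\Psi|^{-1}\delta_\Gamma$. Testing with $\varphi^2/v$ and passing to the limit, we find
\[
 4\int\varphi(x,0)^2\,dx\le\iint|\nabla\varphi|^2\qquad\text{for all }\varphi\in H_0^1(\mathbb R\times(-1,1)).
\]
This fails for $\varphi=(1-|z|)\varphi_1(x)$ when $\varphi_1$ varies slowly.

\emph{Closedness.} Elliptic estimates give limits in $C^1$, with $\sigma$ converging weakly. In the limit, $\Psi\le0$ and $\sigma=-1$ on $(L/4,3L/4)\times(-1,0)$. There $\Delta\Psi\ge0$ and $\Delta\Psi\not\equiv0$. So $\Psi<0$ in this rectangle, and $\Psi_z(L/2,-1)<0$. Conditions \eqref{LP} and (S1)--(S3) now pass to the limit. The functions $-\Psi_x$ (on $0<x<L/2$) and $Y$ remain nonnegative and superharmonic. The first is not identically zero because $m(\Psi)=0$, and the second because $Y_z(0,1)<0$. Both are therefore positive, and the limit is nodal.
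\end{proof}

\begin{prop}\label{isolated}
Every core solution sufficiently close to $\Kc$ belongs to $\Kc$.
\end{prop}

\begin{proof}
We may assume $t>0$. Say that $\lambda$ is \emph{admissible} if $v_\lambda\ge0$ and $\Psi_x(\lambda,z)<0$ for $|z|<1$. We first observe:
\begin{enumerate}
\item[($*$)] Suppose that $v_\lambda$ is positive and superharmonic, and that $\Psi_z(x,-1)<0$ at $x=\lambda$ and $x=\lambda+L/2$. Then all nearby $\lambda$ are admissible for all nearby core solutions.
\end{enumerate}
Indeed, by Hopf's lemma, positivity persists outside small squares at the corners of $\Sigma_\lambda$. Near each corner, $b=0$ and $\Psi$ has a strict sign. So $v_\lambda$ is harmonic there by (S1), and the maximum principle and Hopf's lemma apply in the squares.

Let $\Psi$ be a core solution close to $\Kc$. By ($*$) and Lemma \ref{nodal}, every $\lambda\in[L/8,3L/8]$ is admissible. Also, $\Psi<0$ on $[3L/8,5L/8]\times(-1,0]$, and $\Psi_z<0$ on the lower side of this rectangle. Let $\lambda\ge0$ be the least number such that all of $(\lambda,3L/8]$ is admissible. Then $v=v_\lambda\ge0$.

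We claim that $v$ is superharmonic. By symmetry it suffices to consider $p\in\Sigma_\lambda$ in the lower half. Let $p'$ be its reflection. For almost every $p$ we have $\Psi(p')\ne0$. If $\Psi(p')<0$, then $p'$ is joined to $p_0$ within $\{\Psi<0\}$, so $\sigma(p')=-1\le\sigma(p)$. If $\Psi(p')>0$, then $\Psi>0$ on the segment $[p,p']$, so $\sigma(p)=\sigma(p')$. The term $Ab\cos\alpha x$ also has the right sign, which proves the claim. Moreover, by \eqref{LP},
\begin{equation}\label{phase}
 \int_{\Sigma_\lambda}b\,v\sin\alpha(\lambda-x)=\sin(\alpha\lambda)\int_Sb\,\Psi\cos\alpha x ,
\end{equation}
and the last integral is positive near $\Kc$.

Suppose that $\lambda>0$. Then $v>0$, and ($*$) contradicts the minimality of $\lambda$ unless $\Psi_z(\lambda,-1)=0$. In the latter case we rescale around $(\lambda,-1)$, which we take as the origin of polar coordinates $(r,\varphi)$.

First, $\Psi=O(r^2)$. Otherwise, let $n(r)$ be the maximum of $|\Psi|$ on the half disc of radius $r$. Choose $r_j\to0$ such that $n(r_j)/r_j^2\to\infty$ and $n(r)/r^2\le n(r_j)/r_j^2$ for $r\ge r_j$. The rescaled functions, divided by $n(r_j)$, converge in $C^1_{\rm loc}$ to a nonzero harmonic function in a half plane. This function vanishes on the boundary, grows at most quadratically and has zero gradient at the origin. It is thus a multiple of $r^2\sin2\varphi$, which contradicts $m(\Psi)\le0$.

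Next, $J(r)=r^{-2}\int_{\pi/2}^\pi v\,|\sin2\varphi|\,d\varphi$ satisfies
\[
 (r^5J')'=r^3\int_{\pi/2}^\pi\Delta v\,|\sin2\varphi|\,d\varphi\le0 .
\]
So $J$ is nonincreasing and has a finite positive limit at $0$. Take a limit of the quadratic rescalings of $\Psi$. Denote by $\Psi^l$ its restriction to the left quadrant, and by $\Psi^r$ the reflection of its restriction to the right quadrant. Since $J$ is constant in the limit, $\Psi^l-\Psi^r$ is harmonic and positive. Thus the limit of $\sigma$ is even.

This limit equals $-1$ where $\Psi^r<0$, and is nonnegative where $\Psi^l>0$. The two open sets are therefore disjoint. They cover the quadrant, so one of them is the whole quadrant. If $\Psi^l>0$ everywhere, then $\Psi^l$ is superharmonic, and Hopf's lemma contradicts $m(\Psi)\le0$. If $\Psi^r<0$ everywhere, then the limit is nonpositive and strictly subharmonic in the half plane. Hopf's lemma then contradicts the vanishing of its gradient at the origin.

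Hence $\lambda=0$, and \eqref{phase} forces $v_0\equiv0$. So $\Psi$ is even, and by symmetry $\Psi_x<0$ on all of $(0,L/2)$. Finally, $\Psi(L/4,0)=0$, and the sign of $\Psi(L/4,z)$ follows from Lemma \ref{nodal} and closeness in $C^1$.
\end{proof}

We fix $L_1,L_2$ so that all periods occurring in $\Kc$ lie in $(L_1,L_2)$. We also fix $z_0\in(0,1/4)$ such that $\Psi(0,z)\ge c>0$ for $|z|\le2z_0$ and all elements of $\Kc_0$. In this strip, $\Psi$ vanishes on two regular arcs, on which $|\Psi_x|\ge c$.

\section{A family of auxiliary problems}

For a symmetric $\psi\in C^1(\bar\Omega)$ define
\[
 \psi^\flat(p)=\inf_{\Gamma:\,p_0\to p}\ \max_\Gamma\psi,\qquad
 \psi^\sharp(p)=\sup_{\Gamma:\,p_1\to p}\ \min_\Gamma\psi,
\]
where $\Gamma$ ranges over paths in $\bar\Omega$. These functions are Lipschitz and depend continuously on $\psi$ in the uniform norm. They satisfy $\psi^\sharp\le\psi\le\psi^\flat$, and each is locally constant where it differs from $\psi$. With $f(s)=\min(1,s_+/\eps^2)$, let
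\[
 \omega_1=\eps\bigl(f(-\psi^\flat)-f(\psi^\sharp)\bigr).
\]
Then $|\omega_1|\le\eps$, $\omega_1\psi\le0$ and $\int\omega_1\psi_x=0$. The function $\omega_1$ is constant on each path-connected set where $|\psi|\ge\eps^2$. It equals $\eps$ on such a set if the set contains $p_0$ and $\psi(p_0)<0$. It is nonnegative at every point that is separated from $p_1$ by a curve on which $\psi<0$.

Our unknowns are two symmetric functions $\psi,\theta$ and three numbers $\mu,L,\eps$. Given parameters $d\ge0$, $K\in[0,\infty]$ and $\kappa\in[0,1]$, we consider
\begin{equation}\label{sys}
\begin{gathered}
 \bu\cdot\nabla\theta=\nu\Delta\theta,\qquad \Delta\psi=\omega+\mu b\sin\alpha x,\qquad \omega=(1-\kappa)\theta+\kappa\omega_1,\\
 \psi=Q,\quad\bar\theta_z=-1,\quad\tilde\theta=K\tilde u\quad\text{at }z=-H,\\
 \int_\Omega b\,\psi\sin\alpha x=0 .
\end{gathered}
\end{equation}
For $K=\infty$ the third boundary condition means $\tilde u=0$. The conditions at $z=H$ follow by symmetry. Write $\theta_w=\bar\theta(-H)$, $U_c=-\bar u(-H)$ and $\eps_*=\nu^{1/7}$. We complete the system with two scalar equations and deform it in six stages.

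\begin{enumerate}
\item[I.] Here $d\in[d_1,d_2]$, $K=\infty$, $\kappa=0$ and $\beta\in[0,1]$. The scalar equations are
\begin{equation}\label{scalar}
 \theta(p_0)=\eps,\qquad (1-\beta)(\theta_w-H)+\beta(\eps/\eps_*-1)=0 .
\end{equation}
\item[II.] With $d=d_1$ and $\beta=1$, so that $\eps=\eps_*$, decrease $K$ to $0$.
\item[III.] Decrease $d$ to $0$.
\item[IV.] Increase $\kappa$ to $1$.
\item[V.] Replace $\theta(p_0)=\eps$ by $(1-\beta')(\theta(p_0)-\eps)-\beta'm(\psi)=0$, and increase $\beta'$ from $0$ to $1$.
\item[VI.] Take $\omega=t\omega_1-\eps\bigl((1-t)zb+Ab\cos\alpha x\bigr)$, and let $(t,A)$ run along $\Pi$.
\end{enumerate}

We record three identities. Integrating the equation for $\theta$ shows that
\begin{equation}\label{flux}
 \oint\partial_n\theta=-L
\end{equation}
on every streamline that is a loop, where $n$ points toward the upper wall. It also gives $\overline{w\theta}=\nu(\bar\theta_z+1)$. Since $\int\psi_x\Delta\psi=0$, we obtain
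\begin{equation}\label{mu}
 \mu\alpha\int_\Omega b\,\psi\cos\alpha x=2(1-\kappa)\nu L(\theta_w-H).
\end{equation}
This remains true in Stage VI, with $\kappa=1$. Finally, $\int\psi\Delta\theta=0$ gives the energy identity
\begin{equation}\label{energy}
 \int_\Omega\theta\Delta\psi+2K\|\tilde u\|^2_{\wall}=2L(U_c\theta_w-Q).
\end{equation}
Here $\|\cdot\|_\wall$ is the $L^2$ norm on $z=-H$, and the term containing $K$ is absent if $K=\infty$.

In Stage I with $\beta=0$, identity \eqref{mu} gives $\mu=0$, provided the integral on its left is nonzero. Then $\theta=\Delta\psi$, and $\psi$ solves \eqref{steady}; the condition $\bar\theta_z=-1$ makes the pressure periodic.

In Stages I--V we work in the open set $\Oc$ defined by the following conditions:
\begin{enumerate}
\item[(a)] $\|\nabla w\|<M\eps$;
\item[(b)] $|\theta_w|<H+1$;
\item[(c)] $|\omega|<2\eps$ for $|z|\le z_0$;
\item[(d)] for some $(L^0,\Psi^0)\in\Kc_0$, $|L-L^0|<\eta$ and $|\psi/\eps-\Psi^0|<\eta$ for $|z|\le1-\eta$;
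\item[(e)] $\|\psi-\psi_0\|_{C^1}<\eta$;
\item[(f)] $\eps_*/2<\eps<\nu^{1/9}$.
\end{enumerate}
The constant $M$ will depend only on $L_2$ and $d_2$. After $M$ we choose a small $\eta_1$, in Lemma \ref{lines}, and then $\eta\ll\eta_1$. Note that $\eps^9\le\nu\le(2\eps)^7$ in $\bar\Oc$.

We shall need one linear estimate.

\begin{lem}\label{stokes}
Let $\phi$ have zero mean in $x$ and vanish near the upper wall. Suppose that $\phi=0$ and $\phi_{zz}=K\phi_z$ at $z=-H$. Then $\|\phi\|_{H^3}\le C\|\Delta^2\phi\|_{H^{-1}}$ and $\|\phi\|_{H^4}\le C\|\Delta^2\phi\|$, uniformly in $K\in[0,\infty]$.
\end{lem}

\begin{proof}
Testing with $-\phi_{xx}$ produces $\|\Delta\phi_x\|^2+K\|\phi_{xz}\|_\wall^2$, which bounds $\phi_x$ in $H^2$. Both derivatives of $\phi_{zzz}$ are then bounded in $H^{-1}$, and Ne\v cas' inequality \cite[Ch.~I]{T} bounds $\phi_{zzz}$ in $L^2$. For the second estimate, apply the first to $\phi_x$ and recover $\phi_{zzzz}$ from $\Delta^2\phi$.
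\end{proof}

\section{Estimates away from the walls}

In this section and the next we consider a sequence of solutions in $\bar\Oc$ with $\nu\to0$, all belonging to one of Stages I--V. We pass to subsequences freely. The constants $c,C$ do not depend on the term of the sequence. By \eqref{mu}, (b) and (d),
\begin{equation}\label{musmall}
 |\mu|\le C(1-\kappa)\nu/\eps .
\end{equation}
Let $y=H-|z|$ be the distance to the walls, and let $\rho_0=d_1/16$.

\begin{lem}\label{macro}
In Stages I and II,
\begin{gather}
 \|\theta\|+\|y\nabla\theta\|+\nu\|\psi\|_{H^3}\le C,\qquad\theta_w>0,\label{crude}\\
 \nu\|\psi\|_{H^3(y<\rho_0)}\le C\|(\bu\cdot\nabla)\bu\|_{L^2(y<2\rho_0)}+C\nu .\label{H3}
\end{gather}
In Stages III--V, $|\theta|\le\theta_w\le H$ and $\|\nabla\theta\|\le C$. In Stages I--III, $\psi-\psi_0\to0$ in $C^1$ and $\theta-\psi_0''\to0$ in $L^2_{\rm loc}$.
\end{lem}

\begin{proof}
Consider Stages I and II. By (e), $U_c$ is close to $d^2/2$. So \eqref{energy} bounds $\|\theta\|$ and shows that $\theta_w>0$. For any function $g$ of $\psi$ that vanishes on the walls, testing with $g^2\theta$ gives $\|g\nabla\theta\|\le2\|\theta\nabla g\|$. We take $g=Q^2-\psi^2$, which is comparable to $y$.

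Near the walls, $\nu\Delta^2\psi$ is the curl of $(\bu\cdot\nabla)\bu$. Lemma \ref{stokes}, applied to a cutoff of $\tilde\psi$, together with the equation for the mean flow, gives \eqref{H3}. Since $\bu$ is bounded, \eqref{crude} follows.

If $K=0$, then $\theta=\pm\theta_w$ on the walls, and $2L\theta_w=\|\nabla\theta\|^2\ge2L\theta_w^2/H$. This and the maximum principle give the bounds in Stages III--V.

Now let $\kappa=0$. For a function $g$ of zero mean in $x$, we sum $\sup_z|\hat g|^2\le C\|\hat g\|\,\|\hat g\|_{H^1}$ over the frequencies below and above $J\ge2$, and obtain
\[
 \|g\|_\infty\le C\bigl(\|g_x\|\,\|g\|_{H^1}\log J\bigr)^{1/2}+CJ^{-1}\|g\|_{H^2}.
\]
With $g=\nabla\tilde\psi$ and $J=\nu^{-2}$, condition (a) shows that $\nabla\tilde\psi\to0$ uniformly. Thus $\psi$ converges in $C^1$ to some $\psi_\infty(z)$, and $\theta$ converges weakly in $H^1_{\rm loc}$ to $\psi_\infty''$.

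Let $W=\psi_\infty'$, which is of class $C^1$. On an interval where $W\ne0$, the streamlines are graphs. Integrating \eqref{flux} over a range of levels and passing to the limit, we find $W''=-1$. Hence an interval where $W<0$ cannot have zeros of $W$ at both ends. Also, an interior end of an interval where $W>0$ is a simple zero. Since $W=0$ near $z=0$ by (d), it follows that $W=-(|z|-a)_+^2/2$ for some $a\le H$. The boundary value $Q$ forces $a=1$.
\end{proof}

By the \emph{interior} we mean the whole channel in Stages III--V, and any fixed strip $y\ge c$ in Stages I and II.

\begin{lem}\label{osc}
In the interior, $|\theta|\le C$, $|\nabla\bu|\le C\log(1/\nu)$, and
\[
 \|\bu\cdot\nabla\theta\|^2\le C\nu\log(1/\nu).
\]
\end{lem}

\begin{proof}
In Stages I and II, \eqref{crude} provides a streamline outside the given strip on which $\theta$ is bounded. The maximum principle bounds $\theta$ between this streamline and its mirror image. In all stages, elliptic estimates at scale $\nu$ give $|\nabla\omega|\le C/\nu$. The logarithmic form of the Schauder estimate then bounds $\nabla\bu$.

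Let $Z=\bu\cdot\nabla\theta$. Let $g$ be a cutoff function of $\psi$, or $g=1$ in Stages III--V, where $Z=0$ on the walls. Since $Z=\nu\Delta\theta$,
\[
 \int g^2Z^2=-\nu\int g^2\,\nabla\theta\cdot(\nabla\bu)\nabla\theta-2\nu\int gZ\,\nabla g\cdot\nabla\theta .
\]
The estimate follows from Lemma \ref{macro}.
\end{proof}

Set
\[
 \ell=\eps^{9/4},\qquad e_0=\eps^{5/4}\log(1/\nu).
\]
A level $s$ is \emph{good} if it is a regular value of $\psi$ and $\theta$ oscillates by at most $e_0$ on each component of $\{\psi=s\}$. In Stages I and II we consider only $|s|\le3Q/4$. By the coarea formula, the integral over $s$ of the sum of these oscillations is at most $\int|\bu\cdot\nabla\theta|$. By Lemma \ref{osc} and Sard's theorem, the levels that are not good have measure at most $\ell$.

In Stages I and II, Lemma \ref{macro} provides a streamline $\Gamma$, at a good level $Q_1\in(Q/2,3Q/4)$, on which $\theta\ge c$ and $\oint|\nabla\theta|\le C$. In the other stages let $\Gamma$ be the lower wall and $Q_1=Q$, and regard this level as good. Let $\Omega'$ be the region between $\Gamma$ and its mirror image. Testing with a truncation of $\theta$, we get
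\begin{equation}\label{slab}
 \int_{\Omega'\cap\{a_1<\theta<a_2\}}|\nabla\theta|^2\le C(a_2-a_1).
\end{equation}
The Cauchy-Schwarz inequality turns this into the following statement.
\begin{enumerate}
\item[(J)] Consider parallel segments in $\Omega'$ of length at most $l$, forming a family of transversal measure at least $c$. If each joins $\{\theta\le a_1\}$ to $\{\theta\ge a_2\}$, then $a_2-a_1\le Cl$.
\end{enumerate}
Also, (c) and the maximum principle for $(1-\kappa)\theta$ give
\begin{equation}\label{semi}
 \Delta\psi\ge-5\eps\qquad\text{in }\Omega'\cap\{z\le0\}.
\end{equation}
By (c), (d) and interpolation, $\psi/\eps$ is close to $\Psi^0$ in $C^1$ for $|z|\le z_0/2$. In particular $\bar u(0)=O(\eps)$.

Let $I=[3L/8,5L/8]$ and $R=I\times[-1+\eta_1/2,0]$. By (d), $\psi\le s_0$ on $R$, where $s_0=-c\eta_1\eps$.

\begin{lem}\label{lines}
If $\eta_1$ is small, then for a set of $x\in I$ of measure at least $|I|/2$ we have $\psi_z\le-c\eps$ on the segment $\{x\}\times[-H,-1+\eta_1/2]$.
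\end{lem}

\begin{proof}
By Lemma \ref{nodal} and compactness, $\Psi^0_z\le-c_0$ on $I\times[-1,-1+\eta_1]$, with $c_0$ absolute. By (d), for each $x\in I$ there is a point of $(-1+\eta_1/2,-1+\eta_1)$ at which $\psi_z\le-c_0\eps/2$. By \eqref{semi}, $\psi_{zz}\ge-5\eps-|w_x|$. The integral of $|w_x|$ over $I\times\{|z+1|\le\eta_1\}$ is at most $CM\eta_1^{1/2}\eps$. This proves the claim for $z\ge-1-\eta_1$. For smaller $z$, if there are any, use $\psi-\psi_0\to0$ in $C^1$.
\end{proof}

We call these segments \emph{good lines}. For a regular level $s\in(s_0,Q_1)$, let $B_s$ be the component of $\{\psi<s\}$ containing $R$. Let $\gamma_s$ be the boundary curve of $B_s$ that separates it from the lower wall, and put $\gamma_{Q_1}=\Gamma$. Each $\gamma_s$ crosses every good line exactly once. By (J), for good levels $s<s'$,
\begin{equation}\label{jump}
 \osc_{\gamma_s\cup\gamma_{s'}}\theta\le2e_0+C(s'-s)/\eps .
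\end{equation}

There is $s_*\le Q_1$ such that $\gamma_s$ is contractible for $s<s_*$ and is a loop for $s>s_*$. By (d) and Lemma \ref{nodal}(iv), $\psi\ge-C\eta\eps$ on the boundary of $[0,L]\times[-1+\eta,1-\eta]$. Hence $s_*\ge-C\eta\eps>s_0/2$. If $s<s_*$ is good, the maximum principle gives
\begin{equation}\label{eddy}
 |\theta-\theta(p_0)|\le e_0\qquad\text{on }\bar B_s .
\end{equation}

\begin{lem}\label{edge}
{\rm(i)} If $\theta(p_0)\ge\eps$, then $s_*\le-c\eps^2$.

{\rm(ii)} Suppose that $s_*\le-c\eps^2$. Fix a good level $s_1\in(s_*,s_*+2\ell)$. Let $\gamma=\gamma_{s_1}$, and let $\gamma^+$ be its mirror image. Then $\gamma^+$ and $p_1$ lie above $\gamma$, and $\theta=\theta(p_0)+O(e_0)$ on $\gamma$. In the region $\Cc$ between $\gamma$ and $\gamma^+$ we have $|\theta|\le\theta(p_0)+O(e_0)$. Every streamline in $\bar\Cc$ that is a loop satisfies
\begin{equation}\label{jet}
 \oint|\nabla\psi|\le C\eps,\qquad|\psi|\le C\eps\bigl(\theta(p_0)+\eps\bigr).
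\end{equation}
\end{lem}

\begin{proof}
(i) Choose a good level $s$ below $\min(s_*,0)$ and within $2\ell$ of it. By \eqref{eddy}, $\theta\ge\eps/2$ on $\bar B_s$, and $\theta\le-\eps/2$ on its mirror image. For $|z|\le z_0/2$ these two sets are joined by horizontal segments of length at most $C|s|/\eps$, because $\psi/\eps$ is close to $\Psi^0$ in $C^1$. Then (J) gives $|s|\ge c\eps^2$, and $\ell=o(\eps^2)$.

(ii) The value of $\theta$ on $\gamma$ follows from \eqref{jump} and \eqref{eddy}. In Stages I--IV we have $\theta(p_0)=\eps$. So $\theta<0$ in the part of $\Omega'$ above $\gamma^+$, and $\gamma$ must lie below $\gamma^+$. In Stage V, $\psi\le0$ on the good lines, so $\gamma^+$ does not meet them, and the conclusion is the same. A good line joins $\gamma$ to $R$ within $\{\psi\le s_1\}$. Thus $p_0$ lies below $\gamma^+$, which means that $p_1$ lies above $\gamma$. By the maximum principle, $\theta\le\max_\gamma\theta$ in the part of $\Omega'$ above $\gamma$. The bound in $\Cc$ follows by symmetry.

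Between a loop in $\bar\Cc$ and the line $z=0$ we have $|\Delta\psi|\le C\eps$. This follows from the preceding bound, \eqref{semi} and the symmetry. Stokes' formula and $\bar u(0)=O(\eps)$ give the first estimate in \eqref{jet}.

Now take two such loops, at levels $s<s'$, and let $T$ be the truncation of $\psi$ to $[s,s']$. On the annulus between them, \eqref{flux} and an integration by parts give
\[
 \Bigl|\int\nabla\theta\cdot\nabla T\Bigr|=L(s'-s),\qquad
 \int|\nabla T|^2=\int\nabla T\cdot\nabla\psi\le C\eps(s'-s).
\]
By \eqref{slab}, $s'-s\le C\eps\sup_\Cc|\theta|$. We apply this first to $\gamma$ and $\gamma^+$, and then to $\gamma$ and an arbitrary loop.
\end{proof}

In Stages I--IV, Lemma \ref{edge} applies and gives $s_1=O(\eps^2)$. Let $\Wc$ be the part of $\Omega'$ below $\gamma$. For $s_1\le s\le Q_1$ define
\[
 D(s)=\oint_{\gamma_s}|\nabla\psi|,\qquad F(s)=\eps+\int_{s_1}^s\frac L{D(s')}\,ds' .
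\]

\begin{lem}\label{zone}
In Stages I--IV, $D$ is nondecreasing, $c\eps\le D\le C$, and
\[
 \Delta\psi\ge0,\qquad\theta=F(\psi^\flat)+o(\eps)\qquad\text{uniformly in }\Wc .
\]
If $\kappa=0$, then also
\begin{equation}\label{DF}
 F\ge c(s-s_1)^{1/2},\qquad D\ge cF^2,\qquad D\ge c(s-s_1)^{2/3}.
\end{equation}
\end{lem}

\begin{proof}
In $\Wc$ we have $\theta\ge\eps/2$ by the maximum principle, and $\omega_1\ge0$ because $p_1$ lies above $\gamma$. With \eqref{musmall}, this gives $\Delta\psi\ge0$. Hence $D$ is nondecreasing, and Lemma \ref{lines} bounds it from below. Subharmonicity also shows that $B_s$ has no holes in $\Wc$. So $\psi^\flat$ takes values in $[s,s']$ between $\gamma_s$ and $\gamma_{s'}$.

If $0<s'-s\le\ell$, the annulus between these curves lies between two curves at good levels that differ by at most $5\ell$. By \eqref{jump} and the maximum principle, $\theta$ oscillates on it by at most $Ce_0$. Let $a(s)=D(s)^{-1}\oint_{\gamma_s}\theta|\nabla\psi|$. Computing $\int\nabla\theta\cdot\nabla\psi$ over the annulus in two ways, we get
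\[
 D(s')\bigl(a(s')-a(s)\bigr)=L(s'-s)+\int\bigl(\theta-a(s)\bigr)\Delta\psi .
\]
The last term is at most $Ce_0(D(s')-D(s))$ in absolute value. Divide by $D(s')$ and sum over a fine partition. This yields $|a-F|\le Ce_0\log(1/\eps)=o(\eps)$, which proves the formula for $\theta$.

Let $\kappa=0$. Stokes' formula and \eqref{jet} give $D\le CF$. So $FF'\ge c$, which is the first inequality in \eqref{DF}. At regular levels,
\[
 D'\ge\oint_{\gamma_s}\frac{\Delta\psi}{|\nabla\psi|}\ge\frac{L^2F}{2D}.
\]
Thus $D'\ge cFF'$, which gives the second inequality. Since $F\ge L(s-s_1)/D$, we also have $D^2D'\ge c(s-s_1)$, which gives the third.
\end{proof}

Let $\theta_1$ be the symmetric function equal to $F(\psi^\flat)-\eps$ in $\Wc$ and to $0$ in $\Cc$. It is Lipschitz. In $\Omega'$ we have $\Delta\psi=(1-\kappa)\theta_1+r$ with $|r|\le2\eps$, and $r=\eps+o(\eps)$ in $\Wc$ when $\kappa=0$. Differentiating in $x$ gives $\Delta w=Vw-r_x$. Here $V\ge0$ everywhere, and $V=(1-\kappa)L/D(\psi)$ almost everywhere in $\Wc\cap\{\psi^\flat=\psi\}$. Therefore
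\begin{equation}\label{cacc}
 \int\chi^2\bigl(|\nabla w|^2+Vw^2\bigr)\le C\|\chi(r-\eps)\|^2+C\|\chi'w\|^2,
\end{equation}
with an absolute constant $C$, for every cutoff $\chi(z)$ supported in $\Omega'$. In Stages III and IV we may take $\chi=1$.

\begin{prop}\label{limit}
In Stages I--V, $\psi/\eps$ converges in $C^1_{\rm loc}(S)$ to an element $\Psi$ of $\Kc_0$, and $|\omega|\le\eps+o(\eps)$ for $|z|\le z_0$. In Stages I--III, $\gamma$ converges uniformly to the line $z=-1$. In Stages IV and V, $|\omega|\le C\eps$ everywhere.
\end{prop}

\begin{proof}
It suffices to show that the limit is a core solution. Indeed, by (d) and elliptic estimates it is then close to $\Kc_0$ in $C^1$, and Proposition \ref{isolated} applies. Let $\sigma$ be the weak limit of $-\omega/\eps$. In Stages I--IV, let $\psi^{\rm w}$ equal $\psi-s_1$ below $\gamma$ and $0$ above it. By Lemma \ref{zone}, $\psi^{\rm w}$ is subharmonic in $\Omega'$. It vanishes on $R$.

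\emph{Stages I--III.} By \eqref{DF}, $\Delta\psi^{\rm w}\ge c(\psi^{\rm w})_+^{1/2}$ in $S$. By Lemma \ref{macro}, $\psi^{\rm w}\le o(1)$ on $\partial S$. Comparison with a small multiple of $(|z|-z_1)_+^4$ gives $\psi^{\rm w}\le0$ for $|z|\le z_1$, with $z_1\to1$. By the strong maximum principle, $\psi^{\rm w}=0$ there. So $\gamma$ lies in $z\le-z_1$. It also lies in $z\ge-1-o(1)$, because $\psi-\psi_0\to0$.

Thus compact subsets of $S$ eventually lie in $\Cc$, where $|\Delta\psi|\le\eps+o(\eps)$. Let $\psi^{\rm c}$ be the restriction of $\psi$ to $\Cc$, extended continuously by constants above and below. By the maximum principle and \eqref{jet}, $\psi^{\rm c}/\eps$ is bounded in $L^\infty$, and its gradient is bounded in $L^2$. Its limit vanishes for $|z|>1$, so $\Psi\in H^1_0(S)$. Across $\gamma$, the measure $\Delta\psi^{\rm c}$ has the negative singular part $-|\nabla\psi|\delta_\gamma$. Hence the extension of $\Psi$ by zero has Laplacian at most $1$ in $z<0$. This implies $m(\Psi)\le0$.

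\emph{Stage IV.} Here $Q=0$, so $\theta\le F(0)+o(\eps)\le C\eps$ in $\Wc$. Thus $|\omega|\le C\eps$, and the convergence holds in $C^1(\bar S)$. The maximum principle gives $\psi\le0$ in $\Wc$, so $m(\Psi)\le0$. The limit of $\psi^{\rm w}/\eps$ is nonpositive and subharmonic, and it vanishes on $R$. It is therefore zero. So compact subsets of $\{\Psi\ne0\}$ eventually lie in $\Cc$.

\emph{Conclusion in Stages I--IV.} By \eqref{jet}, the set $\{\Psi\ne0\}$ contains no loop. Hence (S3) holds vacuously. Also $m(\Psi)=0$, since otherwise $\Psi$ would be negative on a line near $z=-1$.

Take a compact connected subset of $\{\Psi\ne0\}$. By \eqref{jet}, it is enclosed by a contractible streamline at a good level of order $\eps$. So $\theta$ oscillates on it by at most $e_0$. Together with the properties of $\omega_1$, this shows that $\sigma$ is constant on each component of $\{\Psi\ne0\}$, that $|\sigma|\le1$, and that (S2) holds. The sign in (S1) follows from the maximum principle. So $\Psi\in\Kc_0$.

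It remains to see that the strip $|z|\le z_0$ lies in $\bar\Cc$, which is already known in Stages I--III. In Stage IV we use the regularity of the zero set of $\Psi$ in the strip. Each point of the strip is joined either to $p_0$ within $\{\psi<s_1\}$ or to $p_1$ within $\{\psi\ge s_1\}$. Neither path can pass from below $\gamma$ to above it. The claim follows by symmetry.

\emph{Stage V.} Now $\omega=\omega_1$ and $\mu=0$. The convergence holds in $C^1(\bar S)$, and (S1)--(S3) follow from the properties of $\omega_1$. We must show that $m(\Psi)=0$.

If $m(\Psi)>0$, the scalar equation gives $\theta(p_0)\ge\eps$. By Lemma \ref{edge}, a loop $\gamma$ at a negative level separates $p_1$ from the lower wall. Below $\gamma$ we have $\Delta\psi\ge0$, so $\psi\le0$ there and $m(\psi)\le0$. This is a contradiction.

If $m(\Psi)<0$, the scalar equation gives $\theta(p_0)\le\eps$. Moreover $\psi\le-c\eps$ on a horizontal line that crosses the good lines, so $s_*\le-c\eps$. This contradicts \eqref{jet} for $\gamma$.
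\end{proof}

\section{Estimates near the walls}

This section concerns Stages I and II, and we work in the lower half of the channel. Write $W=\bar u$. By \eqref{sys}, there is a periodic function $\Phi$, with zero mean on the lower wall, such that
\begin{equation}\label{Phi}
 \Phi_x=\theta\psi_x+\nu\theta_z+\nu,\qquad\Phi_z=\theta\psi_z-\nu\theta_x .
\end{equation}
For $z<-1/4$ we have $\theta=\Delta\psi$. There the momentum equation in \eqref{steady} holds with $p=\Phi-|\bu|^2/2$. Where $u\ne0$, we express it in terms of the slope $\tau=w/u$:
\begin{equation}\label{tau}
 u^2\tau_z=p_x-\nu\theta_z-\nu,\qquad p_z=-u^2\tau_x-\nu\theta_x .
\end{equation}
By Lemma \ref{macro}, $u\le-c$ for $z\le z_1$, for any fixed $z_1<-1$. Let $X(z_1)=\|\nabla\tau\|_{L^2(z<z_1)}$. Splitting at $y=\nu$ and using \eqref{crude}, we also note that
\begin{equation}\label{L1}
 \nu\|\nabla\theta\|_{L^1}\le C\nu^{1/2}=o(\eps^2).
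\end{equation}

\begin{lem}\label{quot}
For fixed $-1-3d/4\le z_1<z_2<-1$,
\[
 X(z_1)\le C\|\tau\|_{L^2(z<z_2)}+C\eps^2\le C\eps .
\]
\end{lem}

\begin{proof}
By \eqref{tau}, $-\nabla\cdot(u^2\nabla\tau)=\nu\Delta\theta$. Test this with $\chi^2\tau$, where $\chi(z)$ decreases from $1$ at $z_1$ to $0$ at $z_2$, and move both derivatives off $\theta$. The boundary term is $\int\theta u_x/u\,dx$, which vanishes for every $K$. We use the identities
\[
 u\Delta\tau=-\theta_x-\tau\theta_z-2\nabla u\cdot\nabla\tau,\qquad
 \Bigl(\frac1u\Bigr)_x+\Bigl(\frac\tau u\Bigr)_z=\frac{2\tau_z}u .
\]
The terms containing derivatives of $\chi$ are estimated by Lemma \ref{osc}, and we obtain
\[
 \int u^2\nabla\tau\cdot\nabla(\chi^2\tau)
 =\nu\int\frac{\chi^2}u\bigl(\theta^2\tau_z-2\theta\nabla u\cdot\nabla\tau\bigr)+O(\nu\log^2\nu).
\]
The integral term on the right is at most $C\nu\|\nabla\bu\|_{L^4}^2\|\chi\nabla\tau\|$. We have $|(\bu\cdot\nabla)\bu|=u^2|\nabla\tau|$. The Gagliardo-Nirenberg inequality, \eqref{H3} and Lemma \ref{osc} therefore give
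\[
 \nu\|\nabla\bu\|_{L^4}^2\le C\|\psi-\psi_0\|_{C^1}\|\chi\nabla\tau\|+C\nu\log^2\nu .
\]
The first term on the right is absorbed, by Lemma \ref{macro}. The last inequality of the statement follows from (a).
\end{proof}

The next lemma extends this control almost up to the core.

\begin{lem}\label{regular}
There is $z_*\to-1$ such that $W<0$ and $|\nabla\tilde\psi|\le|W|/4$ for $z\le z_*$, and
\[
 \int_{-H}^{z_*}\Bigl(\frac{W_z}W\Bigr)_+dz\le C,\qquad
 \int_{z_*}^0|W|\,dz\le C\eps,\qquad
 \|u\nabla\tau\|_{L^2(z<z_*)}\le C\eps .
\]
\end{lem}

\begin{proof}
By (a), $|\tilde\psi|\le C_1\eps$, and the $L^2$ norm of $\nabla\tilde\psi$ on a disc of radius $l$ is at most $Cl^{1/2}\eps$. The interior gradient estimate with $l=\eps^{2/3}$ gives $|\nabla\tilde\psi|\le C\eps^{2/3}$ in the interior.

Fix a large $\Lambda$, and let $z_*$ be the first point at which $\bar\psi=\Lambda\eps$. Then $z_*\to-1$, since $\psi-\psi_0\to0$ and $|\psi|\le C\eps$ in $\Cc$. A line in $\Omega'\cap\{z<0\}$ on which $\bar\psi\ge\Lambda\eps/8$ lies in $\Wc$. So $\bar\psi$ is convex and decreasing in this range, which gives the first integral bound; near the wall use \eqref{crude}. By \eqref{semi} and $W(0)=O(\eps)$, we have $W\le C\eps$ in the lower half. This gives the second integral bound.

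It remains to consider $z\ge-1-d/2$. The curve $\gamma_s$ lies between the lines where $\bar\psi=s\pm C_1\eps$. By Stokes' formula, $D(s)$ lies between the values of $L|W|$ on these lines. So \eqref{DF} gives $|W|\ge c(\Lambda\eps)^{2/3}\ge4|\nabla\tilde\psi|$ wherever $\bar\psi\ge\Lambda\eps/4$. In particular $\psi_z<0$ there, and consequently $\psi^\flat=\psi$ wherever $\bar\psi\ge\Lambda\eps/2$.

Consider a point with $z\le z_*$ and $\psi=s$. Between the two lines above, $W^2$ varies by $2\int\bar\theta\,d\bar\psi$. By \eqref{DF}, this is at most
\[
 C\eps F(s+2C_1\eps)\le C\eps D(s)^{1/2}\le D(s)^2/(2L^2),
\]
provided that $\Lambda$ is large. Hence $|u|\ge cD(s)$, and $\theta^2/u^2\le C/D(s)\le CV$. Since $u\nabla\tau=\nabla w-\tau\nabla u$, $u_z=\theta+w_x$ and $|\tau|\le1$, we obtain
\[
 |u\nabla\tau|^2\le C\bigl(|\nabla w|^2+Vw^2\bigr).
\]
The last estimate now follows from \eqref{cacc}, and from Lemma \ref{quot} for $z\le-1-d/2$.
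\end{proof}

We can now show that the pressure of the eddies, which is of order $\eps^2$, is transmitted to the wall.

\begin{lem}\label{pressure}
We have
\[
 X(-1-d/4)\le C\eps^{15/8},\qquad\|\nabla w\|_{L^2(z<-1-d/4)}\le C\eps^{3/2},
\]
and $\|\tilde p\|_\wall\ge c\eps^2$.
\end{lem}

\begin{proof}
Fix a small $\eta'>0$, and let $\Ec=\|\nabla w\|_{L^2(z<-1+\eta')}\le M\eps$. In this region, $\|\tilde u\|$ and $\sup_z\|w\|_{L^2_x}$ are at most $C\Ec$. Fix $k\ne0$.

\emph{The pressure at $z_*$.} We integrate the equation
\[
 (p+w^2)_z=-(Ww+\tilde uw)_x-\nu\theta_x
\]
from $z_*$ to a point $z\in(-1+\eta'/2,-1+\eta')$. At that point $p=\Phi-|\bu|^2/2$, and \eqref{Phi} gives $|\hat\Phi|\le C\eps\Ec+C\nu|\hat\theta_z|$. Let $\langle\cdot\rangle$ denote the average over such $z$. Lemma \ref{regular} and \eqref{L1} give
\begin{equation}\label{pstar}
 \Bigl|\hat p(z_*)+\tfrac12\bigl\langle\widehat{|\bu|^2}\bigr\rangle\Bigr|\le C|k|\eps\Ec+o(\eps^2),
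\end{equation}
with $C$ independent of $\eta'$. In particular, $|\hat p(z_*)|\le C|k|\eps^2$.

\emph{Transmission.} On $[-H,z_*]$ put $\xi=W^2\hat\tau/(ik)$. Then \eqref{tau} becomes
\[
 \xi'=2\frac{W_z}W\xi+\hat p+q_1,\qquad\hat p'=k^2\xi+q_2,\qquad\xi(-H)=0 .
\]
By Lemma \ref{regular} and \eqref{L1},
\[
 q:=\|q_1\|_{L^1}+\|q_2\|_{L^1}\le C\|\tilde u\|\,\|u\nabla\tau\|+o(\eps^2)\le C\eps\Ec+o(\eps^2).
\]
Write $\xi=g_1\hat p+g_2$, where $g_1(-H)=g_2(-H)=0$ and
\[
 g_1'=2\frac{W_z}Wg_1+1-k^2g_1^2,\qquad
 g_2'=\Bigl(2\frac{W_z}W-k^2g_1\Bigr)g_2+q_1-g_1q_2 .
\]
Lemma \ref{regular} gives $0\le g_1\le C$ and $|g_2|\le Cq$. Now $\hat p'=k^2g_1\hat p+k^2g_2+q_2$. Integrating backward and forward, we find
\begin{equation}\label{both}
 |\hat p(z)|\le|\hat p(z_*)|+Ck^2q,\qquad
 |\hat p(z_*)|\le e^{Ck^2}\bigl(|\hat p(-H)|+Ck^2q\bigr).
\end{equation}

\emph{Upper bounds.} The first inequality in \eqref{both} gives $|\hat\tau|\le C|k|^3\eps^2$ for $z\le-1-d/8$. The mean $\bar\tau=\overline{w(1/u-1/W)}$ is $O(\eps^2)$ in $L^2$. Splitting the frequencies at $J$ in Lemma \ref{quot}, we obtain
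\[
 X(z_1)\le CJ^{7/2}\eps^2+CJ^{-1}X(z_2)
\]
for $-1-d/4\le z_1<z_2\le-1-d/8$. Take $J=\eps^{-1/28}$ and iterate $28$ times. This gives the bound for $X$.

Next, $\nabla w=u\nabla\tau+\tau\nabla u$. We have $\|\tau\|_{L^{48}}\le CX$, and $\|\nabla u\|_{L^{48/23}}\le C\nu^{-1/24}\le C\eps^{-3/8}$ by \eqref{crude}. This gives the bound for $\nabla w$.

\emph{Lower bound.} Apply \eqref{cacc} with a cutoff that rises on $(-1-3d/4,-1-d/2)$ and falls on $(-1+\eta',-1+2\eta')$. On the first interval, $w=o(\eps)$ in $L^2$ by what we have just proved. On the second, $w/\eps\to-\Psi_x$, and $|\Psi_x|\le C\eta'^{3/4}$. Also $r-\eps=o(\eps)$ below $\gamma$. Hence $\Ec\le C\eta'^{1/4}\eps$ eventually.

By Lemma \ref{nodal}(ii), $\Psi_z(\cdot,-1)^2$ is even and strictly increasing on $[0,L/2]$. So its Fourier coefficient at $k=\alpha$ is nonzero. For small $\eta'$, \eqref{pstar} and the second inequality in \eqref{both} give $|\hat p(-H)|\ge c\eps^2$ at this frequency.
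\end{proof}

It remains to estimate the stress produced by the Stokes layer.

\begin{lem}\label{layer}
In Stage I we have $\eps\le C\nu^{1/8}$. In Stages I and II, if $\eps\le\eps_*$, then $\theta_w-d\to0$.
\end{lem}

\begin{proof}
Near the wall we use the coordinates $(x,s)$ with $s=Q-\psi$. They are uniformly bi-Lipschitz, and $s$ is comparable to $y$. By \eqref{Phi} and \eqref{crude}, $\|\nabla\Phi\|\le C$. Along streamlines, $|\partial_x\Phi|\le C\nu(1+|\nabla\theta|)$.

By \eqref{crude}, there is a streamline with $s\in(\nu^{1/2},2\nu^{1/2})$ on which $\|\nabla\theta\|_{L^2_x}\le C\nu^{-3/4}$. On it, $\Phi$ oscillates by at most $C\nu^{1/4}$. Integrating $\partial_s\Phi$ down to the wall, we get
\begin{equation}\label{trace}
 \|\Phi\|_\wall\le C\nu^{1/4}.
\end{equation}
If $K=\infty$, then $\Phi=\tilde p$ on the wall. Lemma \ref{pressure} gives $\eps^2\le C\nu^{1/4}$, which is the first claim.

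Suppose now that $\eps\le\eps_*$. Then $X_*:=\eps^{15/8}=o(\nu^{1/4})$. By \eqref{tau}, \eqref{H3} and Lemma \ref{pressure}, $\|\nabla p\|_{L^2(y<\rho_0)}\le CX_*$. In particular $\|\tilde p\|_{H^{1/2}}\le CX_*$ on the wall. Extend the wall pressure by
\[
 E=\sum_{k\ne0}\hat p(-H)\,e^{ikx-\lambda_ks},\qquad\lambda_k=|k|+(|k|/\nu)^{1/2}.
\]
Then $\|\nabla E\|\le C\nu^{-1/4}X_*\to0$. Let $Z=\Phi-E$. On the wall, $Z$ is the fluctuation of $u^2/2$, and $\|Z\|_\wall\le C\nu^{1/4}$ by \eqref{trace}.

Fix a small $\rho>0$. Let $g(s)$ be a cutoff equal to $1$ on $[0,\rho]$ and supported in $[0,2\rho]$. From \eqref{Phi} we have $\nu\Delta\Phi-\bu\cdot\nabla\Phi=\nu(\theta^2-u)$. Testing with $gZ$ gives
\begin{multline}\label{hopf}
 \int g|\nabla\Phi|^2+\int_\wall Z\Phi_z
 =\int g\nabla\Phi\cdot\nabla E-\frac1\nu\int gZ\,\bu\cdot\nabla E\\
 -\int Z\nabla g\cdot\nabla\Phi-\int gZ(\theta^2-u).
\end{multline}

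The first term on the right tends to zero. For the second, note that $\bu\cdot\nabla E=u\,\partial_xE$ at fixed $s$. Taking Fourier coefficients at fixed $s$, we have $|\hat Z(s)|\le|\hat Z(0)|+s^{1/2}\|\partial_s\hat Z\|$. So this term is at most
\begin{multline*}
 \frac C\nu\sum_k|k|\,|\hat p(-H)|\bigl(\lambda_k^{-1}|\hat Z(0)|+\lambda_k^{-3/2}\|\partial_s\hat Z\|\bigr)\\
 \le CX_*\bigl(\nu^{-1/2}\|Z\|_\wall+\nu^{-1/4}\bigr)\to0 .
\end{multline*}

For the last two terms, write $Z$ as the sum of $p-\bar p(-H)-E$ and a remainder. The first part is $O(X_*)$ in $L^8$. The remainder comes from $|\bu|^2/2$ and is at most $C\rho+o(1)$ on the support of $g$. By \eqref{crude}, $\|\theta\|^2_{L^{16/7}}\le C\nu^{-1/4}$. On the support of $\nabla g$, the function $\nabla\Phi$ converges in $L^2$ to a bounded function. Hence both terms are at most $C\rho+o(1)$.

The boundary term in \eqref{hopf} vanishes if $K=\infty$. Otherwise we substitute $\Phi_z=u\theta-\nu\theta_x$ and $\theta=\theta_w+K\tilde u$. The part containing $\theta_x$ is a total derivative. Since $\tilde u\to0$ uniformly, the boundary term equals $(U_c^2+o(1))K\|\tilde u\|^2_\wall+o(1)$.

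We conclude from \eqref{hopf} and \eqref{Phi} that
\[
 \|\theta\|^2_{L^2(s<\rho)}+K\|\tilde u\|_\wall^2\le C\rho+o(1).
\]
Since $\rho$ is arbitrary, $\theta-\psi_0''\to0$ in $L^2(\Omega)$ and $K\|\tilde u\|^2_\wall\to0$. Now \eqref{energy} gives $\frac12d^2\theta_w-\frac16d^3=\frac13d^3+o(1)$.
\end{proof}

\section{Existence of the travelling waves}

We first collect the preceding estimates.

\begin{prop}\label{apriori}
For suitable $M$ and $\eta$ and all small $\nu$, no solution in Stages I--V lies on $\partial\Oc$.
\end{prop}

\begin{proof}
Take a sequence of solutions in $\bar\Oc$ with $\nu\to0$. We show that (a)--(f) eventually hold strictly. Conditions (c), (d) and (e) follow from Lemma \ref{macro} and Proposition \ref{limit}.

For (a), we have $\|\nabla w\|\le C_0\eps+o(\eps)$, where $C_0$ depends only on $L_2$ and $d_2$. In Stages I and II this follows from Lemma \ref{pressure} and \eqref{cacc}, with a cutoff that varies only for $|z|\in(1+d/2,1+3d/4)$. In Stages III and IV it follows from \eqref{cacc} with $\chi=1$. In Stage V it follows from $|\Delta\psi|\le\eps$. We fix $M>C_0$.

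After Stage I, condition (f) is trivial, and (b) follows from Lemmas \ref{macro} and \ref{layer}. In Stage I we have $\theta_w>0$, and $\eps=o(\nu^{1/9})$ by Lemma \ref{layer}. If $\theta_w=H+1$, then \eqref{scalar} gives $\eps\le\eps_*$, which contradicts Lemma \ref{layer}. If $\eps=\eps_*/2$, the same lemma gives $\theta_w<H$. Then the left side of the second equation in \eqref{scalar} is negative, which is again a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cont}]
Rescale the channel to a fixed one. We work in the space of symmetric pairs $(\psi,\theta)\in(H^2\cap C^1)\times H^{3/2}$, together with $(\mu,L,\eps)$. Given a point of this space, define $(\psi^\circ,\theta^\circ)$ by the linear problem
\[
 \nu\Delta\theta^\circ=\bu\cdot\nabla\theta,\qquad
 \Delta\psi^\circ=(1-\kappa)\theta^\circ+\kappa\omega_1+\mu b\sin\alpha x,
\]
with the boundary conditions in \eqref{sys}. In Stage VI we modify the second equation in the obvious way.

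If $K=0$, these are two successive Poisson problems. If $K>0$, then $\kappa=0$, and the nonzero modes solve a coercive biharmonic problem. By Lemma \ref{stokes}, $(\psi^\circ,\theta^\circ)$ is bounded in $H^3\times H^2$ on bounded sets, uniformly in $K$. By uniqueness, it depends continuously on the data and on all parameters, including $K=\infty$.

Adjoining the three scalar equations, we write each stage as the zero set of a compact perturbation of the identity. For fixed $\nu$, the solutions in $\bar\Oc$ are bounded, by \eqref{energy} and elliptic regularity. We may therefore intersect $\Oc$ with a large ball. By Proposition \ref{apriori}, the Leray-Schauder degree on $\Oc$ is constant through Stages I--V.

In Stage VI we use the set $\Oc'$ where (f) holds and $(t,A,L,\psi/\eps)$ is within $\eta$ of $\Kc$ in the uniform norm. Here $\mu=0$ by \eqref{mu}, and $\theta$ is bounded and does not enter the other equations. As $\nu\to0$, solutions in $\bar\Oc'$ converge in $C^1$ to core solutions, by the properties of $\omega_1$. By Proposition \ref{isolated}, the limits lie in $\Kc$. So for small $\nu$ there are no solutions on $\partial\Oc'$. At $(t,A)=(1,0)$, the solutions in either $\Oc$ or $\Oc'$ are close to $\Kc_0$ and satisfy $|\omega|\le\eps$. Hence the two sets contain the same solutions, and the two degrees agree by excision.

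At $t=0$ we may also deform the drift in the equation for $\theta$ to zero. The degree then reduces to that of the three scalar equations in $(\mu,L,\eps)$, evaluated at
\[
 \psi=\eps\Psi_*+g_L\,(\eps A_0\cos\alpha x-\mu\sin\alpha x).
\]
The phase condition is a nonzero multiple of $\mu$, and one equation is $\eps=\eps_*$. At $\mu=0$ the remaining equation is $\Psi_*'(-1)+A_0g_L'(-1)=0$. By \eqref{gL}, it has exactly one root, and its left side is strictly increasing in $L$. This solution lies in $\Oc'$, so the degree is $\pm1$.

Thus the degree is nonzero in Stage I with $\beta=0$, where every solution solves \eqref{steady}. Let $d$ vary in $[d_1,d_2]$, with $\nu=8H^3/G$ and $G$ large. We use the continuation theorem of \cite{LS}: if a family of compact perturbations of the identity has nonzero degree and no zeros on the boundary, then a connected set of zeros joins the two ends of the parameter interval. The resulting solutions are smooth by elliptic regularity. They satisfy $\|\psi-\psi_0\|_{C^1}\to0$ by Lemma \ref{macro}.
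\end{proof}

\section{Comparison with the plane Poiseuille flow}

The plane Poiseuille flow corresponds to $\delta=1$ in Theorem \ref{main}. For $\delta<1$ the limiting profile consists of the two halves of a Poiseuille flow of height $\delta h$, separated by a uniform stream. The mean velocity of the waves satisfies
\[
 U=\frac1N\,\frac{Ph^2}{12\nu L_x},
\]
so the same pressure gradient transports $N$ times less fluid than in the laminar flow. Their mean rate of energy dissipation is $UP/L_x=12N\nu U^2/h^2$, which is $N$ times the laminar rate at the same mean velocity.

\begin{rmk}
The limiting parabolic layers carry only the fraction $\delta$ of the wall stress. The remaining fraction is produced in the Stokes layers. By (f) and Lemma \ref{layer}, the velocity of the eddies in the core, relative to $U$, lies between constant multiples of $\Rey^{-1/7}$ and $\Rey^{-1/8}$. Thus a wave of vanishing amplitude can change the friction by an arbitrarily large factor.
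\end{rmk}

\begin{rmk}
We do not know whether the solution of Remark \ref{triangle} is the only element of $\Kc_0$. If it is, then the periods in Theorem \ref{main} converge to $2(1-\delta)h/\sqrt3$. We make no claim about the stability of the waves. The constants in Sections 5 and 6 depend on $d_1$ in a way that we have not quantified. For this reason the proof gives no rate for the growth of $C_f\,\Rey$, and it does not decide whether the constant upper bound of \cite{CD,RRT} is attained.
\end{rmk}

\end{document}
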